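\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Loss of Uniqueness from Smooth Data for the\\ Incompressible Porous Media Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an incompressible active scalar can lose uniqueness although it starts from smooth data and there is neither a force nor a boundary. We construct a $C^\infty$ periodic solution of the 2D incompressible porous media equation which blows up in finite time and then continues in uncountably many ways. The continuations miss being Lipschitz by at most a power of a logarithm, and they conserve every Casimir. Each is a limit of classical solutions whose initial data converge in $C^\infty$ to the same function. The proof uses two interlaced families of waves. The first forms the singularity. The second carries a choice made at infinite frequency down to finite frequency.
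\end{abstract}

\section{Introduction}
An active scalar is a density transported by a velocity field which the density itself determines. The basic question about such a model is whether it is deterministic. The purpose of this paper is to answer this question negatively, for smooth initial data, for the incompressible porous media (IPM) equation
\begin{equation}\label{ipm}
\rho_t+u\cdot\nabla\rho=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=-\partial_{x_1}\rho,\qquad x\in\T^2 .
\end{equation}
The relation between $u$ and $\rho$ is Darcy's law. As in the surface quasi-geostrophic (SQG) equation, it is a divergence free singular integral.

The uniqueness theory for active scalars descends from Yudovich \cite{Y63,Y95}. For the class containing \eqref{ipm}, Azzam and Bedrossian \cite{AB}, improving on Rusin \cite{Rusin}, proved uniqueness as long as $\nabla\rho\in L^2_tBMO_x$. Such solutions are log-Lipschitz, and they pointed out how far this is from the regularity of the known counterexamples. For IPM, convex integration gives non-unique bounded solutions \cite{CFG,Shv,Sz}, and H\"older continuous ones with exponent below $1/9$ \cite{IV}. However, by the usual energy estimate, a weak solution can leave a smooth one only by increasing $\int\rho^2$. For the 2D Euler equations, conservative non-unique solutions were found by Vishik \cite{Vishik} with a force, and very recently without one \cite{Choi,Coi,HQSZ}. There the initial vorticity is already unbounded.

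These results leave open whether the dynamics can itself carry a smooth state to one from which uniqueness fails. This requires a singularity. For IPM, singularities were constructed with a force by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} (see also \cite{ABC}), and without a force by Zheng \cite{Zheng} and Dai \cite{Dai}. Those theorems concern the solution up to the singular time. Dahne and \v Sver\'ak \cite{DS} raise the question of uniqueness beyond it for fluids, and show that it can fail for the complex Ginzburg-Landau equation.

In \S\ref{sec:main} we construct a smooth solution of \eqref{ipm} which blows up and branches into uncountably many renormalized solutions, all with modulus of continuity $r|\log r|^\kappa$ (Theorem \ref{thm:main}). Thus the uniqueness theorem of \cite{AB} fails within a power of a logarithm, even for $C^\infty$ data. In \S\ref{sec:classical} we show that every branch is a limit of classical solutions (Theorem \ref{thm:classical}). Hence no refinement of the initial data allows one to predict classical solutions beyond a fixed time, which is the scenario proposed by Lorenz \cite{Lorenz}. We are not aware of an earlier result of either kind for an unforced incompressible fluid equation.

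The solutions are sums of waves of two types. The \emph{carriers} have large gradients. Each is amplified from a smooth seed by its predecessor, just before the singular time, when the gradient of the predecessor is almost vertical. This amplification mechanism comes from \cite{CMZ,Zheng}. The \emph{signals} have small gradients and are amplified by the carriers just after the singular time, in the reverse order. Each signal is seeded by the mean flux of the next finer one, so that in the limit no signal leaves a trace in the data. Chains of this general type appear in \cite{Choi} and, for Navier-Stokes, in \cite{CP,CDP}.

Three points are needed to combine the two mechanisms. First, the carriers remain violently unstable after the singular time. We avoid exciting these instabilities by keeping the last few phases as independent variables and solving the equation to very high order in a Gevrey class. (High order approximate solutions are a standard defence against instability; see \cite{Grenier} and the unforced blow-up constructions \cite{ZhengE,Zheng}.) Second, a signal must fit inside all the finer carriers, so these cannot shrink to a point. We tune their amplitudes pointwise so that a whole Cantor set becomes singular at once. Third, a signal must influence its predecessor across an intervening carrier, and this rests on a positivity property, \eqref{transfer} below. We do not optimize $\kappa$. The argument uses the growth of wave amplitudes in IPM and does not cover SQG.

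\subsubsection*{Notation and Conventions}
\begin{definition}[Weak Solution]
A continuous $\rho$ with continuous velocity $u$ is a weak solution of \eqref{ipm} if $\rho_t+\nabla\cdot(\rho u)=0$ in distributions. It is renormalized if $\beta(\rho)_t+\nabla\cdot(\beta(\rho)u)=0$ for all $\beta\in C^1(\mathbb R)$.
\end{definition}
We write $\T=\mathbb R/2\pi\mathbb Z$, $\xi=(\xi^{(1)},\xi^{(2)})$ and $\xi^\perp=(-\xi^{(2)},\xi^{(1)})$. We fix an odd Gevrey-2 function $f$ on $\T$ with $f(\theta)=\theta$ for $|\theta|\le1$. The initial time is $-1$ and the singular time is $0$.

The construction has two parameters. First $B$ is chosen large, and then $L_0$. Constants $C$ do not depend on $B$, $L_0$ or the stage $j$. Put
\[
L_j=L_0^{B^j},\qquad k_j=\lceil e^{L_j}\rceil,\qquad R_j=\exp\sqrt{L_j}\qquad(j\ge-1).
\]
At stage $j\ge0$ we abbreviate
\begin{gather*}
k=k_j,\quad K=k_{j+1},\quad R=R_j,\quad L=L_{j+1},\quad \ell=L_{j+2},\\
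M=L^{40},\quad \Lambda=L_j^{41},\quad \eps=k^{-1/4},\quad N=\lfloor R\rfloor .
\end{gather*}
Only finitely many values of $C$ occur, and for each of them we have, for all $j$,
\begin{equation}\label{scales}
M^C\le\ell,\qquad L_{j+3}^C\le R_{j-1},\qquad R^C\le k,\qquad k^C\le R_{j+1},\qquad e^{C\Lambda}\le K .
\end{equation}
We use these inequalities without comment.

\section{Lemmas}\label{sec:lemmas}
We begin with the ordinary differential equations behind the construction. Put
\[
m(\xi)=-\frac{\xi^{(1)}\xi^\perp}{|\xi|^2},\qquad \gamma(\xi,G)=-m(\xi)\cdot G .
\]
Suppose that $\Theta$ is transported by the flow, $\xi=\nabla\Theta$ and $G=\nabla\rho$. To leading order, a wave $W=K^{-1}af(K\Theta)$ has velocity $m(\xi)W$, and $\dot a=\gamma(\xi,G)a$. Where $f'=1$ it changes the gradient to $G+a\xi$. The next wave may use any of the transported phases $\Theta-\rho/H$, with $H$ constant.

\begin{definition}
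A pair of Lipschitz curves $\xi,G:[-1,1]\to\mathbb R^2$ is \emph{$(M,\Delta)$-admissible} if, with $\tau=-\Delta$ and $\gamma=\gamma(\xi,G)$,
\begin{itemize}
\item[(a)] $|\xi|,|G|\le M$, \ $|\dot\xi|,|\dot G|\le3M^2$ \ and \ $\frac12\le\xi^\perp\cdot G\le2$;
\item[(b)] $|\xi^{(1)}(\tau)|\le\Delta$ and $\xi^{(2)}(\tau)>0$;
\item[(c)] $\gamma(t)\le-(t-\tau)/M$ for $t\ge\tau+\Delta/4$, and $\int_t^\tau\gamma\ge(\tau-t)^2/M$ for $t\le\tau-\Delta/4$;
\item[(d)] $\int_s^t\gamma\ge-\log M$ whenever $s\le t$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:ode}
Let $(\xi,G)$ be $(M,\Delta)$-admissible with $\Delta=\ell^{-8}$. Let $\tau'\in[-\Delta/4,0]$, $h=\ell^{30}$ and $h_*=(1-\ell^{-12})h$. Define
\begin{gather*}
\dot a=\gamma a,\qquad a(\tau')=h-G^{(1)}(\tau')/\xi^{(1)}(\tau'),\\
G'=G+a\xi,\qquad \xi'=\xi-G'/h,\qquad \xi_*=\xi-G'/h_*,\\
\gamma'=\gamma(\xi',G'),\qquad\gamma_*=\gamma(\xi_*,G'),\qquad a_*(t)=\exp\Big(-\int_t^1\gamma_*\Big).
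\end{gather*}
Then $0<a\le2h$, $a\ge h/2$ on $[\tau,0]$, and the following hold.
\begin{itemize}
\item[(i)] $\int_s^t\gamma'$ and $\int_s^t\gamma_*$ are at least $-31\log\ell$ whenever $s\le t$.
\item[(ii)] $\xi'(\tau')$ is a positive multiple of $(0,1)$. For $t\ge-\Delta/2$ we have $(\tau'-t)\gamma'(t)\ge\ell^{-17}(\tau'-t)^2$, and for $t\le-\Delta/2$ we have $\int_t^{\tau'}\gamma'\ge\ell^4$.
\item[(iii)] For some $t_*\in(\ell^{-7},\ell^{-5})$, $\gamma_*>0$ on $[0,t_*)$ and $\gamma_*<0$ on $(t_*,1]$. On $[0,\ell^{-7}]$ we have $\gamma_*\ge4$ and $a_*\le2a_*(0)$.
\item[(iv)] $a_*(t)\le e^{-\ell^4}$ whenever $a(t)\ge h_*-2M^2$, and in particular at $t=0$.
\end{itemize}
\end{lemma}

The proof is elementary and is given in the appendix. Here $\xi'$ will be the direction of the next carrier and $\xi_*$ that of a signal. Note that $\xi'^\perp\cdot G'=\xi_*^\perp\cdot G'=\xi^\perp\cdot G$ and $|G'|\le\ell^{31}$. Hence both vectors have length between $\ell^{-32}$ and $5M$.

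We next describe functions of several fast variables. Let $I=[-1,0]$ or $[0,1]$, let $n\le4$, and put
\[
\lambda_0=1,\qquad\lambda_1=k,\qquad\lambda_2=k^4,\qquad\lambda_3=K,\qquad\lambda_4=K^4 .
\]
We consider smooth functions of $t\in I$ and $z=(y,\theta_1,\dots,\theta_n)\in\T^{2+n}$. We write $\partial_i=\partial_{\theta_i}$, and $\langle\cdot\rangle_i$ for the mean in $\theta_i$. A function has \emph{level} $l\ge1$ if it is independent of $\theta_{l+1},\dots,\theta_n$ and has mean zero in $\theta_l$. It has level $0$ if it is independent of $\theta$. Every $F$ is uniquely a sum of functions $F_l=P_lF$ of level $l$. A product of functions of different levels has the higher level.

A \emph{frame} consists of diffeomorphisms $X(t,\cdot)$ of $\T^2$ with $X(0,y)=y$, and phases $\Theta_i(t,y,\theta_1,\dots,\theta_{i-1})$ with $\Theta_i-y_2$ periodic. It defines new coordinates
\[
t,\qquad x=X(t,y),\qquad\varphi_i=\theta_i-\lambda_i\Theta_i .
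\]
Let $D_t$ and $D$ be the derivatives in $t$ and $x$ in these coordinates, while $\partial_t$ is taken at fixed $z$. The physical function $F^\flat(t,x)$ is the restriction of $F$ to $\varphi=0$. By the chain rule,
\[
D=(\nabla X)^{-T}\nabla_y+\sum_i\lambda_i\xi_i\partial_i,\qquad\xi_i=D\Theta_i ,
\]
and similarly for $D_t$. The coefficient of $\partial_i$ is independent of $\theta_i,\dots,\theta_n$, so $D$ and $D_t$ preserve levels.

To record where, and how strongly, a function depends on $\theta_i$, we use \emph{weights} $\omega_i(t,y,\theta_1,\dots,\theta_{i-1})\in[0,1]$ which vanish outside time-independent compact sets $U_i$. A weight is \emph{monotone} if $\omega_i(s)\le R\,\omega_i(t)$ for $|s|\le|t|$. Let $\omega_\alpha$ be the product of the $\omega_i$ over those $i$ for which $\partial_z^\alpha$ contains $\partial_i$. With $0/0=0$, put
\[
[F]_r=\sum_\alpha\frac{r^{|\alpha|}}{(\alpha!)^2}\frac{|\partial_z^\alpha F|}{\omega_\alpha},\qquad\norm F_r=\sup_{t,z}[F]_r .
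\]
We write $F=O(A)$ if $\norm F_{R^{-C}}\le R^CA$, and $F=O_1(A)$ if $F_l=O(A/\lambda_l)$ for all $l$. For pointwise quantities, $O(A)$ means at most $R^CA$. An operator $T$ is $O(A)$ if there is $C_0$ such that, for each $C'$ used below and some $C=C(C')$,
\[
\norm{TF}_{r-\delta}\le R^CA\norm F_r\qquad\text{whenever }R^{-C'}\le\delta<r\le R^{-C_0},
\]
and likewise for bilinear operators. Given positive functions $\mu_l(t)$, an estimate holds \emph{relative to $\mu$} if it holds for the norms $\max_l\norm{F_l/\mu_l}_r$. We use the following standard facts.
\begin{itemize}
\item[(N1)] $[FG]_r\le[F]_r[G]_r$ and $[\nabla_zF]_{r-\delta}\le C\delta^{-2}[F]_r$. The operators $P_l$, and $\partial_l^{-1}$ on level $l$, are bounded.
\item[(N2)] For $r'\le r$, the terms of $[F]_{r'}$ with $\alpha\ne0$ sum to at most $(r'/r)[F]_r$. So if $F=O(1)$, then for some $r=R^{-C}$ we have $[e^F]_r\le2e^F$, and $[1/F]_r\le2/|F|$ wherever $|F|\ge R^{-2}$.
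\item[(N3)] For a function of level $l$, Poincar\'e's inequality in $\theta_l$ supplies the factor $\omega_l$ also in the derivatives without $\partial_l$. In particular the function vanishes outside $U_l$.
\item[(N4)] Let a map have unweighted norm at most $A$ at radius $1/A$. Composition with it changes norms by a bounded factor, if the radius $r$ is reduced to $(r/A)^C$. If the map is a diffeomorphism with Jacobian at least $1/4$, its inverse has norm at most $A^C$ at radius $A^{-C}$. This follows by rescaling from the stability of Gevrey classes under composition and inversion \cite{Komatsu}.
\end{itemize}

\begin{definition}\label{def:conf}
A \emph{configuration} is a frame with weights, together with functions $\rho$, $\psi$ and $u=D^\perp\psi$, such that the following holds. Write
\[
\cM=D_t+u\cdot D=\partial_t+b\cdot\nabla_z,\qquad b_0=\cM y,\quad b_i=\lambda_i\cM\Theta_i .
\]
Then
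\begin{gather*}
X-y=O(1),\qquad\tfrac12\le\det\nabla X\le2,\qquad\Theta_i-y_2,\ \rho,\ u=O_1(1),\\
b=O(\eps),\qquad|\xi_i|\ge1/R\ \text{ on }U_i,\qquad|D\rho_0|\le2L_j^{40}.
\end{gather*}
Its \emph{transport error} is $\cM\rho$ and its \emph{Darcy error} is $D\cdot D\psi+D^{(1)}\rho$.
\end{definition}

By induction on $i$ we have $\xi_i=O(1)$, so $D=O(\lambda_l)$ on level $l$. For $l\ge1$ put $\gamma_l=\gamma(\xi_l,D\rho_0+\dots+D\rho_{l-1})$. The next lemma says that the linearized equation is almost triangular.

\begin{lemma}\label{lem:lin}
There is a level preserving operator $\cG$, which is $O(\lambda_l^{-2})$ on level $l$, such that $D\cdot D\cG=1+O(e^{-N})$ on divergences. Put $V=-D^\perp\cG D^{(1)}$ and $\cL w=\cM w+Vw\cdot D\rho$, and let $\cL_{il}=P_i\cL P_l$ and $\gamma_0w=-Vw\cdot D\rho_0$.
\begin{itemize}
\item[(i)] $V=O(1)$, and $V=m(\xi_l)+O(\lambda_{l-1}/\lambda_l)$ on level $l\ge1$. For $v,w$ of the same level $l\geq 1$, the operator $\cQ(v,w)=Vv\cdot Dw$ is $O(\lambda_{l-1})$.
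\item[(ii)] $\cL_{ll}=\partial_t-\gamma_l+O(\eps)$, and $\cL_{il}=O(1)$ for $i>l$. For $i<l$,
\begin{equation}\label{flux}
\cL_{il}w=P_iD\cdot(u_lw_l+\rho_lVw_l),\qquad\text{so that }\ \cL_{il}=O(\lambda_i/\lambda_l).
\end{equation}
\item[(iii)] For $l=0,1$, the solution operator of $(\partial_t-\gamma_l)w=F$, $w(0)=0$, on level $l$ is $O(1)$ relative to $e^{\Lambda|t|}$. For $l\ge2$ it is $O(1)$ relative to both $1$ and $e^{\Lambda|t|}$, provided that $\omega_1,\dots,\omega_{l-1}$ are monotone and
\begin{equation}\label{weight}
\omega_l(s)\exp\int_s^t\gamma_l\le R\,\omega_l(t)\qquad\text{for }|s|\le|t| .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
On level $l\ge1$ we have $D\cdot D=\lambda_l^2|\xi_l|^2\partial_l^2+O(\lambda_l\lambda_{l-1})$. Let $\cG$ be the first $N$ terms of the Neumann series about the leading part. If we spend $\delta/N$ of the radius on each term, each term gains a factor $R^C\lambda_{l-1}/\lambda_l\le1/e$. This gives the bounds on $\cG$ and $V$. The bound on $\cQ$ follows because $m(\xi_l)\cdot\xi_l=0$.

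On level $0$ let $\cG$ be the exact inverse of the Laplacian in $x$. Put $S=(\nabla X)^{-T}$ and $J=\det\nabla X$. Then $\phi=\cG D\cdot F$ solves $\nabla_y\cdot(JS^TS\nabla_y\phi)=\nabla_y\cdot(JS^TF)$. Apply $\partial_y^\alpha$, test with $\partial_y^\alpha\phi$, and sum in the norm
\[
|F|_r=\sum_\alpha r^{|\alpha|}(\alpha!)^{-2}\norm{\partial_y^\alpha F}_{L^2},
\]
first over $|\alpha|$ bounded. By (N2), the terms in which a derivative falls on a coefficient contribute at most $rR^C(|D\phi|_r+|F|_r)$. Hence $|D\phi|_r\le C|F|_r$ for $r\le R^{-C}$. A right side of mean zero is treated in the same way. It follows that $|\gamma_0w|_r\le CL_j^{40}|w|_r\le\Lambda|w|_r$. Passing between $|\cdot|_r$ and $\norm\cdot_r$ costs $\delta$ in the radius and $C\delta^{-C}$ in size. This proves (i) and, by Gr\"onwall's inequality, (iii) for $l=0$.

For the diagonal blocks in (ii), use $\cM=\partial_t+O(\eps)$ and (i). Since $D_t$ preserves levels, the other blocks come from $u\cdot Dw_l+Vw_l\cdot D\rho$. For $i>l$ this gives $u_i\cdot Dw_l+Vw_l\cdot D\rho_i$. For $i<l$ it gives \eqref{flux}, because $u_l$ and $Vw_l$ are divergence free.

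Finally, for $l\ge1$ we have $w(t)=\int_0^t\exp(\int_s^t\gamma_l)F(s)\,ds$. So (iii) follows from (N2), (N3) and the bound $|\gamma_1|\le|D\rho_0|\le\Lambda$.
\end{proof}

To \emph{add} $w=O(1)$ to a configuration means to replace $\rho$ by $\rho+w$ and $\psi$ by $\psi-\cG D^{(1)}w$, in the same frame. The transport error becomes $\cM\rho+\cL w+\cQ(w,w)$, and the Darcy error changes by $O(K^4e^{-N})$. All corrections are found with the following lemma.

\begin{lemma}\label{lem:iter}
Suppose that, relative to some $\mu$, a linear operator $\cL^0$ has a linear right inverse $\cS=O(1)$, that $\cE$ (linear) and $\cQ$ (bilinear) are $O(\eps)$, and that $F=O(A)$ with $A\le1$. Then there is $w=O(A)$ in the range of $\cS$ with $\cL^0w+\cE w+\cQ(w,w)=F+O(e^{-N})$, relative to $\mu$.
\end{lemma}
\begin{proof}
Let $w^0=0$ and $w^{i+1}=\cS(F-\cE w^i-\cQ(w^i,w^i))$, and spend $r/(10N)$ of the radius on each step. By induction, each step multiplies the norm of $w^{i+1}-w^i$ by at most $\eps R^C\le1/e$. Take $w=w^{N+1}$.
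\end{proof}

\begin{lemma}\label{lem:phase}
Suppose that the weights are monotone, that $\nabla_z\Theta^*$ is periodic, and that $\cM\Theta^*=O_1(A)$ with $A\le1$. Then there is $\Theta=\Theta^*+O_1(A)$, equal to $\Theta^*$ at $t=0$, with $\cM\Theta=O(e^{-N})$.
\end{lemma}
\begin{proof}
As above, $P_l\cM P_l=\partial_t+O(\eps)$. Also $P_i\cM w_l$ equals $u_i\cdot Dw_l$ for $i>l$ and $P_iD\cdot(u_lw_l)$ for $i<l$. Relative to $\mu_l=1/\lambda_l$, these blocks are $O(1)$ and $O(\eps)$ respectively. The lower triangular part is inverted by integrating in time, level by level. Apply Lemma \ref{lem:iter} with $\cQ=0$.
\end{proof}

\begin{lemma}\label{lem:wave}
Consider a configuration with $n\in\{3,4\}$ phases in which $\rho,\psi$ are independent of $\theta_n$ and $\cM\rho=O(K^{-10})$. Suppose that the proviso of Lemma \ref{lem:lin}(iii) holds for $2\le l\le n$. Let $W=O(p)$ have level $n$ and solve $\partial_tW=\gamma_nW$, where $K^{-5}\le p\le1/\lambda_n$. Then there is $w$ with
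\[
w(0)=0,\qquad w_n=O(\eps p),\qquad w_l=O(p\lambda_n^{-1/2}e^\Lambda)\quad(l<n),
\]
such that adding $W+w$ gives a configuration with transport error $O(e^{-N})$. The change in $b$ is $O(K^{-1/3})$.
\end{lemma}
\begin{proof}
Take $\mu_n=p$ and $\mu_l=p\lambda_n^{-1/2}e^{\Lambda|t|}$ for $l<n$. Since $\rho_n=u_n=0$, the operator $\cL$ does not couple level $n$ to the others. By Lemma \ref{lem:lin}, relative to $\mu$ it is within $O(\eps)$ of a lower triangular operator with inverse $O(1)$.

Relative to $\mu$, the operator $\cQ$ is $O(\lambda_{n-1}\lambda_n^{-1/2})$ when both arguments have level $n$, and $O(\lambda_n^{-1/2}e^\Lambda)$ otherwise. Both bounds are at most $\eps$. Apply Lemma \ref{lem:iter} with $F=-\cM\rho-\cL W-\cQ(W,W)=O(\eps)$, including $\cQ(W,\cdot)+\cQ(\cdot,W)$ in $\cE$.

The change in $b_i$ is $O(\lambda_ip)$ for $i<n$. The change in $b_n$ is $\lambda_n\xi_n\cdot V(W+w)=O(\lambda_{n-1}p+\lambda_n^{1/2}pe^\Lambda)$.
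\end{proof}

\section{Non-uniqueness of weak solutions to \eqref{ipm}}\label{sec:main}
\begin{theorem}[Branching at a Singularity]\label{thm:main}
There are $\kappa<\infty$, $\rho_{\rm in}\in C^\infty(\T^2)$ and renormalized weak solutions $\rho^\varsigma$ of \eqref{ipm} on $[-1,1]$, indexed by $\varsigma\in\{\pm1\}^{\mathbb N}$, with $\rho^\varsigma(-1)=\rho_{\rm in}$ and the following properties.
\begin{itemize}
\item[(a)] They coincide on $[-1,0]$ and are smooth on $[-1,0)$, and $\norm{\nabla\rho^\varsigma(t)}_\infty\to\infty$ as $t\uparrow0$.
\item[(b)] Uniformly in $\varsigma$ and $t$, for $|x-x'|\le1/2$,
\[
|\rho^\varsigma(t,x)-\rho^\varsigma(t,x')|+|u^\varsigma(t,x)-u^\varsigma(t,x')|\le{\rm const}\cdot|x-x'|\,\big|\log|x-x'|\big|^\kappa .
\]
\item[(c)] The functions $\rho^\varsigma(1)$ are pairwise distinct. For every $t\in(0,1]$, uncountably many of the $\rho^\varsigma(t)$ are distinct.
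\end{itemize}
\end{theorem}

The proof is by induction. Stage $j$ consists of one \emph{past} configuration on $[-1,0]$ and, for each element of $\{\pm1\}^j$, a \emph{future} configuration on $[0,1]$. We call these the branches. Each has two phases, together with a candidate $\Theta_3(t,y,\theta_1,\theta_2)$ for the next phase. Quantities on $[-1,1]$ are obtained by gluing the past to any one future. We require five conditions.
\begin{itemize}
\item[\textbf{C1}] The bounds of Definition \ref{def:conf} hold with $C=1$ in the symbol $O$. So do the bounds $\Theta_3-y_2=O_1(1)$ and $\rho_2=O(k^{-5})$, and the bound $O(e^{-\ell})$ for $\cM\Theta_3$ and for both errors. Moreover, with $d=L^{-30}/(L^{12}-1)\in[M^{-2},1]$,
\[
|D\rho_0|\le L_j^{40},\qquad|D\rho|,|Du|\le M/2,\qquad|\xi_3-\xi_2-d\,D\rho|\le1/R_{j-1}.
\]
\item[\textbf{C2}] Let $\sigma=\rho_2(0)$, regarded as a time-independent function of $z$. At $t=0$, the functions $\Theta_1,\Theta_2,\Theta_3$ and $\rho-\sigma$ are independent of $\theta_2$ and of the branch, and $\Theta_2=\Theta_3-d(\rho-\sigma)$.
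\item[\textbf{C3}] There is a nonempty compact $E\subset\T^2$ with the following property. Let $E^s$ be its closed $s/R$-neighborhood and $Q^s=E^s\times\{|\theta_1|\le(1+s)/10\}$. Then $U_1\supset E^9$ is the same on all branches, $\omega_1=\one_{U_1}$ and $U_2=Q^0$. In the past, and when $j=0$, we have $\omega_2=0$. Otherwise $\omega_2=\one_{U_2}\min(1,a_2)$, where $a_2(t)=\exp(-\int_t^1\gamma_2)$.
\item[\textbf{C4}] Let $G=D(\rho-\sigma)$. At each point of $Q^9\times\T$ the pair $(\xi_3,G)$ is $(M,\ell^{-8})$-admissible and $|\xi_3^\perp\cdot G-1|\le\frac12-2^{-j-1}$. If $j\ge1$, then also $\int_t^\tau\gamma_3\ge L^3$ for $t\le-L^{-8}$, where $\tau=-\ell^{-8}$.
\item[\textbf{C5}] If $j\ge1$, then at each point of $Q^0$,
\[
a_2(s)\le Ma_2(t)\ \text{ for }s\le t,\qquad a_2(0)\le2e^{-L^4},\qquad\gamma_2\le1\ \text{ on }[L^{-5},1].
\]
Also, $\nu=\gamma_2a_2(0)/a_2$ satisfies $\nu\ge-1/R_{j-1}$ on $[0,1]$ and $\nu\ge1$ on $[0,L^{-7}]$.
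\end{itemize}

\begin{remark}
Level $1$ is the latest carrier, level $2$ is the latest signal, and all older waves are in level $0$. By \textbf{C2}, the seed $\sigma$ is the only discrepancy between the past and a future at $t=0$. The inductive step trades it for a much smaller seed at a much higher frequency.
\end{remark}

\begin{proposition}\label{prop}
Stage $j+1$ can be constructed from stage $j$, each future giving rise to two. Moreover:
\begin{itemize}
\item[(a)] $\rho^\flat$ and $u^\flat$ change by at most $K^{-1/2}$ in $L^\infty$;
\item[(b)] if $j\ge1$ and $t\le-L^{-8}$, then $\rho^\flat(t)$ changes by at most $c_q/K$ in $C^q$, with $c_q$ independent of $j$;
\item[(c)] the two new futures differ by at least $K^{-5}$ in $L^\infty$ at each $t\ge\ell^{-5}$;
\item[(d)] the new past satisfies $\norm{\nabla\rho^\flat(0)}_\infty\ge\ell$ and $\norm{\nabla^2\rho^\flat(0)}_\infty\le K^2$.
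\end{itemize}
\end{proposition}
\begin{proof}
We work on every branch. First subtract from $\psi$ the operator $\cG$ applied to the Darcy error. That error becomes $O(e^{-N})$, while $\cM\rho$ and $\cM\Theta_3$ remain $O(e^{-\ell})$. Next, $\cM y=O_1(1)$, since its part of level $l\ge1$ is $(\nabla X)^{-1}u_l$. Lemma \ref{lem:phase} gives
\begin{equation}\label{labels}
Y(t,y,\theta_1,\theta_2)=y+O_1(1),\qquad Y(0)=y,\qquad\cM Y=O(e^{-N}),
\end{equation}
which we keep for Step 4. All cutoffs below take values in $[0,1]$. They are Gevrey-2 mollifications of indicator functions at scale $1/(10R)$ or larger, so they are $O(1)$.

\medskip\noindent\emph{Step 1: the carrier.}
At each point of $Q^9\times\T$, apply Lemma \ref{lem:ode} to $(\xi,G)=(\xi_3,G)$ with $\tau'=-L_{j+3}^{-8}$. We use the notation of that lemma from now on. The function $a(0)$ is determined by the past, so it is independent of $\theta_2$ and of the branch. Let $\chi(y,\theta_1)$ equal $1$ on $Q^6$ and vanish outside $Q^7$. Put
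\[
U_3=Q^7\times\T,\qquad a_3=a(0)\exp\int_0^t\gamma_3,\qquad W_3=K^{-1}\chi a_3f(\theta_3).
\]
In the past $a_3=a$, and we take $\omega_3=\one_{U_3}a/(2h)$. In the future $D\sigma=O(1/k)$, so $a_3=(1+O(\eps))a$ and $\gamma_3\le1$, and we take $\omega_3=\one_{U_3}$. In both cases \eqref{weight} holds for $l=3$. By \textbf{C5} it also holds for $l=2$, and $\omega_2$ is monotone.

Admissibility gives $|\xi_3^{(1)}(\tau')|\ge1/R$, so $W_3=O(1/K)$ by (N2). We apply Lemma \ref{lem:wave} with $p=1/K$.

For $j\geq 1$ and $t\le-L^{-8}$, \textbf{C4} gives $\omega_3\le e^{-L^3}$. Up to a constant depending on $q$, the change of $\rho^\flat(t)$ in $C^q$ is therefore at most
\[
(R^CK)^{q+1}e^{-L^3}+(R^Ck^4)^{q+1}K^{-3/2}e^\Lambda .
\]
This proves (b), since the past density will not be changed again. From now on we use $\omega_3=\one_{U_3}$ on all branches, which only decreases norms.

\medskip\noindent\emph{Step 2: the signal.}
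We now have $\cM\Theta_3=b_3/K=O(K^{-4/3})$. Also $\cM\sigma=b\cdot\nabla_z\sigma=O(k^{-5})$, and its part of level $3$ is $u_3\cdot D\sigma=O(K^{-1}k^{-1})$. So Lemma \ref{lem:phase} gives a phase
\begin{equation}\label{phase4}
\Theta_4=\Theta_3-(\rho-\sigma)/h_*+O_1(\eps),\qquad\cM\Theta_4=O(e^{-N}).
\end{equation}
On $Z=Q^5\times\T\times\{|\theta_3|\le1\}$ we have $\chi=f'=1$, and therefore, pointwise,
\begin{equation}\label{model}
D\rho=G'+O(\eps),\qquad\xi_4=\xi_*+O(\eps),\qquad\gamma_4=\gamma_*+O(\eps).
\end{equation}
Let $U_4=Q^2\times\T\times\{|\theta_3|\le1/20\}$. In the past we put $\omega_4=0$ and go to Step 4. In the future, put
\[
a_4=\exp\Big(\int_0^t\gamma_4-\int_0^1\gamma_4|_{\theta_2=0}\Big),\qquad\omega_4=\one_{U_4}\min(1,a_4).
\]
The normalization is independent of $\theta_2$, so $\log a_4=O(1)$ on $U_4$ with the weight $\omega_2$. By \textbf{C1}, $\xi_3$ and $G$ vary by at most $3/R_{j-1}$ with $\theta_2$. Hence
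\begin{equation}\label{a4}
|a_4/a_*-1|\le\ell^C/R_{j-1}.
\end{equation}
By Lemma \ref{lem:ode}(i), $a_4\le2\ell^{31}$, the weight $\omega_4$ is monotone, and \eqref{weight} holds for $l=4$.

Let $\tilde\chi(y,\theta_1)$ equal $1$ on $Q^1$ and vanish outside $Q^2$. Let $\beta(\theta_3)$ be a fixed cutoff which equals $1$ near $0$ and vanishes for $|\theta_3|\ge1/20$. For either sign, apply Lemma \ref{lem:wave} with $p=K^{-5}$ to
\[
W_4=\pm K^{-5}\tilde\chi\beta a_4f(\theta_4).
\]
This produces the two new futures. For $l=3,4$, with $p_3=K^{-1}$ and $p_4=K^{-5}$, they satisfy
\begin{equation}\label{leading}
\rho_l=W_l+O(\eps p_l),\qquad u_l=m(\xi_l)W_l+O(\eps p_l).
\end{equation}
The functions $\gamma_2,\gamma_3,\gamma_4$ have changed by $O(\eps)$. We keep these symbols for the original ones, so that $\dot a_l=\gamma_la_l$.

\medskip\noindent\emph{Step 3: removing the seed.}
If $j=0$ there is no seed and we skip this step. Otherwise replace $\omega_2$ by $\one_{U_2}$. Then $\sigma=O(e^{-L^4})$, by (N3) and \textbf{C5}. We will add $-\sigma+w$, where $w(0)$ has level $4$ and $w$ remains tiny for all time. Put
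\[
\mu_0=\mu_1=\mu_2=e^{-L^4/2}e^{\Lambda t},\qquad\mu_3=K\mu_2/\lambda_2,\qquad\mu_4=K^5\mu_2/\lambda_2 .
\]
Relative to $\mu$, each of $\sigma$, $\cL\sigma$, $\cM\rho$ and $\cQ$ is $O(\eps)$. By Lemma \ref{lem:lin} and \eqref{leading}, so is every off-diagonal block of $\cL$, except for $\cL_{10},\cL_{20},\cL_{21}$ and $\cL_{34},\cL_{24},\cL_{23}$, which are $O(1)$.

Let $\cL^0$ consist of the operators $\partial_t-\gamma_l$, the first three of these blocks, and the leading parts of the last three. To solve $\cL^0w=F$, we find $w_0$ and $w_1$ by Lemma \ref{lem:lin}(iii) and absorb their contribution into $F_2$. By \eqref{flux}, what remains is
\begin{equation}\label{system}
\begin{aligned}
(\partial_t-\gamma_4)w_4&=F_4,\\
(\partial_t-\gamma_3)w_3+K\partial_3(\xi_3\cdot J_4)&=F_3,&\qquad J_4&=2m(\xi_4)\langle W_4w_4\rangle_4,\\
(\partial_t-\gamma_2)w_2+\lambda_2\partial_2(\xi_2\cdot J_3)&=F_2,& J_3&=\langle J_4\rangle_3+2m(\xi_3)\langle W_3w_3\rangle_3 .
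\end{aligned}
\end{equation}
The last equation amplifies by about $e^{L^4}$ or more before the time $t_1=L^{-5}$. We prevent this by choosing $w_4(0)$ so that $w_2(t_1)=0$.

Let $(\bar w_4,\bar w_3)$ solve the first two equations with zero initial data. Let $(W_4,\hat w_3)$ solve them with $F_3=F_4=0$ and $\hat w_3(0)=0$. Denote the corresponding fluxes by $\bar J_l$ and $\hat J_l$. For any $g(y,\theta_1,\theta_2)$ we may take $w_4=\bar w_4+gW_4$ and $w_3=\bar w_3+g\hat w_3$. Then $w_2(0)=w_2(t_1)=0$ if and only if
\begin{equation}\label{control}
\lambda_2\partial_2(g\cT)=\int_0^{t_1}\frac{a_2(0)}{a_2}\big(F_2-\lambda_2\partial_2(\xi_2\cdot\bar J_3)\big)dt,\qquad\cT=\int_0^{t_1}\frac{a_2(0)}{a_2}\,\xi_2\cdot\hat J_3\,dt .
\end{equation}
We have $\hat w_3=O(K^{-9})$ and $\cT=O(K^{-10})$. We claim that
\begin{equation}\label{transfer}
\cT\ge\ell^{-32}K^{-10}\qquad\text{on }U_2\times\T .
\end{equation}

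Assume this for the moment. The right side of the first equation in \eqref{control} has level $2$ and is $O(e^{-L^4/2})$ when $F=O(1)$ relative to $\mu$, because $e^{\Lambda t_1}\le2$. Applying $\partial_2^{-1}$ and dividing by $\lambda_2\cT$, we obtain $g=O(K^{10}e^{-L^4/2}/\lambda_2)$, supported in $U_2\times\T$. Then $w_3=O(\mu_3)$ and $w_4=O(\mu_4)$. We integrate the equation for $w_2$ from $t_1$ in both directions. By \textbf{C5} the propagator is at most $M$, so $w_2=O(\mu_2)$.

Thus $\cL^0$ has a right inverse which is $O(1)$ relative to $\mu$, and whose range consists of functions with initial value of level $4$. Lemma \ref{lem:iter} gives $w$ such that adding $-\sigma+w$ leaves a transport error $O(e^{-N})$. This correction is $O(e^{-L^4/3})$, so it does not affect any of the earlier estimates.

It remains to prove \eqref{transfer}. On $U_2$ we have $\chi=\tilde\chi=1$. Let $c=2\langle f^2\rangle\langle\beta^2\rangle K^{-10}$, and define $P$ by $cP=2\langle W_3\hat w_3\rangle_3$. Since $f'=1$ on the support of $\beta$, integration by parts in $\theta_3$ gives
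\[
c(\dot P-2\gamma_3P)=2a_3\langle\xi_3\cdot\hat J_4\rangle_3,\qquad P(0)=0,\qquad\hat J_4=2\langle f^2\rangle K^{-10}\beta^2a_4^2\,m(\xi_4).
\]
By \textbf{C1}, \eqref{model} and \eqref{a4}, we may replace $\xi_2,\xi_4,\gamma_3,a_3,a_4$ by $\xi-dG,\ \xi_*,\ \gamma,\ a,\ a_*$. All these quantities are at most $\ell^C$, and $\gamma<0$ on $[0,1]$, so this changes $\cT/c$ by at most $\ell^C/R_{j-1}$. From $m(\xi_*)\cdot\xi_*=0$ and $m(\xi_*)\cdot G'=-\gamma_*$ we get
\[
m(\xi_*)\cdot\xi=-\gamma_*/h_*,\qquad m(\xi_*)\cdot G=-\gamma_*(1-a/h_*).
\]
With $S=a_*^2$, so that $\dot S=2\gamma_*S$, we obtain $\dot P=2\gamma P-a\dot S/h_*$ and
\[
\frac2c\,\xi_2\cdot\hat J_3=2d\gamma P+\Big(d-\frac{da+1}{h_*}\Big)\dot S=\dot\cV,\qquad\cV=d(P+S)-\frac S{h_*}.
\]
The function $\tilde P=P+aS/h_*$ solves $\dot{\tilde P}=2\gamma\tilde P-\gamma aS/h_*$, so it is nonnegative. Hence
\[
\cV=d\tilde P+\big(d(h_*-a)-1\big)S/h_*\ \ge\ \big(d(h_*-a)-1\big)S/h_* .
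\]
Recall that $d\ge M^{-2}$. By Lemma \ref{lem:ode}(iv), $\cV\ge-e^{-\ell^4}$ on $[0,1]$ and $|\cV(0)|\le e^{-\ell^4}$. For $t\ge\ell^{-5}$ we have $a_*\ge1$ by (iii). So $h_*-a>2M^2$ by (iv), and $\cV\ge1/h$. Integrating by parts and using \textbf{C5} and $|\cV|,|\nu|\le\ell^C$,
\[
\frac2c\,\cT\ \ge\ \Big[\frac{a_2(0)}{a_2}\cV\Big]_0^{t_1}+\int_0^{t_1}\nu\cV\,dt-\frac{\ell^C}{R_{j-1}}\ \ge\ \frac{L^{-7}-\ell^{-5}}h-\frac{\ell^C}{R_{j-1}}\ \ge\ \ell^{-31}.
\]
This proves \eqref{transfer}.

\medskip\noindent\emph{Step 4: the next stage.}
Let $\sigma'=\rho_4(0)$. At $t=0$, $\rho-\sigma'$ is the old value of $\rho-\sigma$ plus $W_3(0)$, so it is independent of $\theta_2$, $\theta_4$ and the branch. We have $\cM\sigma'=O(K^{-5})$. Also $\cM\Theta_3=O(K^{-4/3})$, and its part of level $4$ is $u_4\cdot\xi_3=O(K^{-5})$. Lemma \ref{lem:phase} gives
\begin{equation}\label{phase5}
\Theta_5=\Theta_3-(\rho-\sigma')/h+O_1(\eps),\qquad\cM\Theta_5=O(e^{-N}).
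\end{equation}
On $Z\times\T$ the relations \eqref{model} still hold, and $D\Theta_5=\xi'+O(\eps)$.

We now absorb $\theta_1,\theta_2$ into the slow variable. By \eqref{labels}, $Y^\flat$ is transported by a divergence free field up to a negligible error. So its Jacobian lies in $[\frac12,2]$, and, being homotopic to the identity, it is a diffeomorphism. Let $X'(t,\cdot)$ be its inverse. Let $\zeta(t,y')$ be the value of $(y,\theta_1,\theta_2)$ at $x=X'(t,y')$, $\varphi_1=\varphi_2=0$. We replace every function $F$ by $F(t,\zeta(t,y'),\theta_3,\theta_4)$.

This is the restriction to $\varphi_1=\varphi_2=0$. It commutes with $D$ and $\cM$, and it leaves $F^\flat$ unchanged. The new frame is $X',\Theta_3,\Theta_4$, and the new candidate is $\Theta_5$. Levels $3$ and $4$ become levels $1$ and $2$, and the others become level $0$. By (N4), all our bounds persist at radius $k^{-C}\ge1/R_{j+1}$, with factors at most $k^C\le R_{j+1}$.

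By \eqref{labels}, $\partial_t\zeta$ equals the old $b$ up to a negligible error, so $|\zeta(t)-\zeta(0)|=O(\eps)$. Hence if $\zeta\in Q^s$ at one time, then $\zeta\in Q^{s+1}$ at all times. The map $\zeta(0,\cdot)$ is $k^2$-Lipschitz and is the same on all branches. Put
\[
E'=\{y':\zeta(0,y')\in Q^3\},\qquad U_1'=\{y':\zeta(0,y')\in Q^8\}.
\]
We will use the following observation. Suppose $|\xi_i|\ge1/R$ at some point. Since $D\xi_i=O(\lambda_{i-1})$, we can give $\theta_i$ any value by moving $x$ a distance $O(1/\lambda_i)$ along $\xi_i$, with $\varphi=0$. The slower variables then move by $O(\eps)$. In particular $E'\ne\emptyset$. We check the five conditions.

\textbf{C3}. At all times, the old $U_3$ lies over $U_1'$, the old $U_4$ lies over the new $Q^0$, and the new $Q^9$ is mapped into $Z$. This also gives the required lower bounds on $|\xi_3|$ and $|\xi_4|$. On the new $Q^9$, the new $\xi_2,\xi_3,G$ are within $O(\eps)$ of the curves $\xi_*,\xi',G'$ attached to the point $\zeta(0,y')$. So the new $a_2$ is $(1+O(\eps))a_*$, and by \eqref{a4} the old $\omega_4$ is at most twice the new $\omega_2$.

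\textbf{C1}. The new $b$ is $(\cM Y,b_3,b_4)$. We have $b_3,b_4=O(K^{-1/3})$, and $\cM Y=O(1/K)$ because $u$ has changed by $O(1/K)$ since \eqref{labels}. Both errors and $\cM\Theta_5$ are $O(K^4e^{-N})$, which is below $e^{-L_{j+3}}$. The new $D\rho_0$ is within $1$ of the old $D\rho$, and $|D\rho|,|Du|\le ChM\le\ell^{31}$. The bound on the new $\rho_2$ is \eqref{leading}. The relation between the wave vectors follows from \eqref{phase4} and \eqref{phase5}, since the new $d$ is $1/h_*-1/h$.

\textbf{C2} holds because the remainders in \eqref{phase4} and \eqref{phase5} vanish at $t=0$.

\textbf{C4}. The bounds on the time derivatives follow from the new \textbf{C1} and the identity $\partial_tDF=D\cM F-(Du)^TDF-b\cdot\nabla_zDF$. The other conditions follow from Lemma \ref{lem:ode}(i),(ii) and the remark after it, because the errors $O(\eps)$ are smaller than $L_{j+3}^{-C}$.

\textbf{C5} follows in the same way from Lemma \ref{lem:ode}(i),(iii),(iv). Here we use that where $\gamma_*<0$, we have $\gamma_*a_*(0)/a_*\ge-\ell^{31}e^{-\ell^4}$.

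Finally, (a) holds because the total change is $O(1/K)$. For (c), the observation above gives at each time a point at which $\tilde\chi=\beta=f(\theta_4)=1$. There $|W_4|\ge\frac34K^{-5}$ for $t\ge\ell^{-5}$, while the corrections made after the choice of sign are $O(\eps K^{-5})$. For (d), the same observation gives a point of $Z$ at $t=0$. There $|G'|\ge h/(4M)-M$, and $D^2\rho=O(K)$ everywhere in the past.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Stage $0$ is the steady solution $\rho=-f(x_1)$, $u=(0,f(x_1))$, with $X=(y_1,y_2+tf(y_1))$. With $\tau=-\ell^{-8}$, take
\[
\Theta_1=\Theta_3=y_2+\tau f(y_1),\qquad\Theta_2=\Theta_3-d\rho,\qquad E=\{0\},\qquad U_1=\T^2 .
\]
Then $b$ and both errors vanish. On $E^9$ we have $\xi_3=(\tau-t,1)$ and $G=(-1,0)$, so $\xi_3^\perp\cdot G=1$ and $\gamma=(\tau-t)/(1+(\tau-t)^2)$. Hence \textbf{C1-5} hold.

Given $\varsigma$, let $\rho^{j},u^{j}$ be the functions $\rho^\flat,u^\flat$ of stage $j$ on the corresponding branches. By Proposition \ref{prop}(a) they converge uniformly. The jump of $\rho^j$ at $t=0$ is $\sigma^\flat$, which tends to zero, and so do both errors. For $\beta\in C^1$, away from $t=0$,
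\[
\beta(\rho^j)_t+\nabla\cdot(\beta(\rho^j)u^j)=\beta'(\rho^j)(\cM\rho)^\flat\to0 .
\]
So the limit $\rho^\varsigma$ is a renormalized solution, and on $[-1,0]$ it is independent of $\varsigma$. By Proposition \ref{prop}(b) it is smooth for $t<0$. By (d) and (a) of the proposition, $\rho^\varsigma(0)$ has difference quotients of size $\ell/2$ at distance $K^{-3}$, for every $j$. So it is not Lipschitz, and (a) follows by lower semicontinuity.

If $k_{j+1}^{-1/2}\le r<k_j^{-1/2}$, the increments of $\rho^\varsigma$ and $u^\varsigma$ over distance $r$ are at most $L_j^{40B}r+4k_{j+1}^{-1/2}$. Since $L_j\le2|\log r|$, this gives (b) with $\kappa=40B$.

If two sequences first differ in place $j+1$, then at each $t\ge L_{j+2}^{-5}$ the solutions differ in $L^\infty$ by at least $k_{j+1}^{-5}-4k_{j+2}^{-1/2}>0$. This gives (c).
\end{proof}

\section{Instability Results for Classical Solutions}\label{sec:classical}
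One might hope to select a branch by approximating with classical solutions. The next theorem shows that this excludes none of them.

\begin{theorem}[Finite Horizon of Predictability]\label{thm:classical}
For every $\varsigma$ there are solutions $\tilde\rho^j\in C^\infty([-1,1]\times\T^2)$ of \eqref{ipm} such that $\tilde\rho^j(-1)\to\rho_{\rm in}$ in $C^\infty$, and $\tilde\rho^j\to\rho^\varsigma$ in $C([-1,1];C^\alpha)$ for all $\alpha<1$.
\end{theorem}
\begin{remark}
In particular, for each $t\in(0,1]$, the classical solution map from time $-1$ to time $t$ has no continuous extension to $\rho_{\rm in}$. This is so even from the $C^\infty$ topology to that of distributions.
\end{remark}
\begin{proof}
Fix $j\ge1$, and let $\sigma$ be the seed of the future selected by $\varsigma$. We propagate it backward. In the past configuration take $\omega_2=\one_{U_2}$. Then $\sigma=O(e^{-L^4})$, and \eqref{weight} holds for $l=2$ by the first inequality of \textbf{C5}. Lemmas \ref{lem:lin} and \ref{lem:iter}, with $\mu_l=e^{-L^4/2}e^{\Lambda|t|}$, give $w=O(e^{-L^4/3})$ with $w(0)=0$, such that after adding $\sigma+w$ both errors are $O(e^{-\ell})$. The functions $(\sigma+w)^\flat$ tend to zero in every $C^q$ as $j\to\infty$.

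By \textbf{C2}, the modified past and the future glue to a continuous $\bar\rho$ on $[-1,1]$. Let $\bar u$ be its exact Darcy velocity. Then
\[
\norm{\bar\rho_t+\bar u\cdot\nabla\bar\rho}_{L^2}\le e^{-\ell/2},\qquad|\nabla\bar\rho|,|\nabla\bar u|\le M,\qquad\norm{\bar\rho}_{H^3}\le K .
\]
Let $\tilde\rho^j$ be the classical solution with $\tilde\rho^j(-1)=\bar\rho(-1)$. It remains smooth while its $H^3$ norm is finite, and the logarithmic derivative of that norm is at most $C(\norm{\nabla\tilde\rho^j}_\infty+\norm{\nabla\tilde u^j}_\infty)$ \cite{CGO}. As long as these two norms are at most $2M$, this and the $L^2$ energy estimate give
\[
\norm{\tilde\rho^j}_{H^3}\le Ke^{CM},\qquad\norm{\tilde\rho^j-\bar\rho}_{L^2}\le e^{CM-\ell/2}.
\]
By interpolation, $\norm{\tilde\rho^j-\bar\rho}_{H^{5/2}}\le e^{-\ell/20}$. Since $H^{5/2}\subset C^1$, a continuity argument shows that $\tilde\rho^j$ exists and satisfies this bound on $[-1,1]$.

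Finally, $\rho^j(-1)\to\rho_{\rm in}$ in $C^\infty$ by Proposition \ref{prop}(b). Also $\rho^j\to\rho^\varsigma$ in $C^\alpha$ uniformly in time, by interpolation between Proposition \ref{prop}(a) and the gradient bound in \textbf{C1}.
\end{proof}

\section*{Appendix: Proof of Lemma \ref{lem:ode}}
\begin{proof}
Here $\lesssim$ and $\approx$ hide factors $M^C$, which are at most $\ell^{1/10}$. Write $G=p\xi+q\xi^\perp$. By (a), $|\xi|\approx q\approx1$, $|p|\le2M^2$ and $|\dot p|,|\dot q|\lesssim1$. Also $\gamma=q\xi^{(1)}$. By (b), $|\gamma(t)|\lesssim\Delta+|t-\tau|$, and $\xi^{(2)}\approx1$ on
\[
J=\{t:|t-\tau|\le\ell^{-5}\}.
\]
By (c), $-\gamma\approx-\xi^{(1)}\approx t-\tau$ for $t\ge-\Delta/2$. In particular $|a(\tau')-h|\lesssim\ell^8$. Integrating $\gamma$ and using (c) and (d), we find that $0<a\le2h$ and
\begin{equation}\label{abounds}
|a-h|\lesssim h\ell^{-14}\ \text{ if }|t-\tau|\le2\ell^{-7},\qquad h-a\gtrsim h\ell^{-10}\ \text{ off }J,\qquad a\gtrsim h\ \text{ if }t\ge\tau .
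\end{equation}

Let $H\in\{h,h_*\}$, and let $\xi_H=\xi-G'/H$ and $\gamma_H=\gamma(\xi_H,G')$. Put $v=H-a-p$ and $n=(v^2+q^2)^{1/2}$. Then $H\xi_H=v\xi-q\xi^\perp$ and $1\lesssim n\lesssim h$. Off $J$ we have $v\gtrsim\ell^{20}$. A direct computation gives
\begin{equation}\label{identity}
\gamma_H=H\,\frac{\gamma v+\xi^{(2)}q^2}{n^2}=\frac d{dt}\log\frac an+\frac{H\xi^{(2)}q^2}{n^2}+\frac{\gamma pv-\gamma q^2-v\dot p+q\dot q}{n^2}.
\end{equation}
The last term is $\lesssim1/n$ in size, so its integral is negligible. The same is true of the middle term off $J$, and on $J$ the middle term is positive. Using (d), for $s\le t$ we obtain
\begin{equation}\label{gain}
\int_s^t\gamma_H\ \ge\ \int_{[s,t]\cap J}\frac{H\xi^{(2)}q^2}{n^2}-31\log\ell .
\end{equation}
This proves (i).

Suppose that $v$ crosses the interval $[4M^2,4M^2+1]$ between the times $s$ and $t$. This happens in $J$, where $|\dot v|\lesssim h\ell^{-5}$. So the integral in \eqref{gain} is $\gtrsim\ell^5$, and
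\begin{equation}\label{cross}
\int_s^t\gamma_H\ge\ell^4 .
\end{equation}
If $H=h_*$ and $a(t)\ge h_*-2M^2$, then $v(t)\le4M^2$, while $v(1)\gtrsim\ell^{20}$. Also $a(0)\ge h_*$ by \eqref{abounds}. This proves (iv).

For $t\ge-\Delta/2$ put $g=H-a-G^{(1)}/\xi^{(1)}$. Then $H\xi_H^{(1)}=g\xi^{(1)}$, so
\[
\gamma_H=H\gamma g/n^2,\qquad|g-v|\lesssim\ell^8 .
\]
On this interval $-\dot a\gtrsim h\Delta=\ell^{22}$, while the derivative of $G^{(1)}/\xi^{(1)}$ is $\lesssim\ell^{16}$ in size. Hence $\dot g,\dot v\gtrsim h\Delta$.

Let $H=h$. Then $g(\tau')=0$, so $(\tau'-t)\gamma'\gtrsim\Delta^2(\tau'-t)^2$ for $t\ge-\Delta/2$. By \eqref{identity}, $v(\tau')=-\xi^{(2)}q^2/\gamma\approx\ell^8$. So $\xi'(\tau')$ is vertical and points upward. Since $h\Delta^2=\ell^{14}$, we have $v(-\Delta/2)<0$, and \eqref{cross} completes the proof of (ii).

Let $H=h_*$. On $[0,\ell^{-7}]$, \eqref{abounds} gives $-g\approx-v\approx\ell^{18}$. So $\gamma_*\approx\ell^{12}|\gamma|$ and $\ell^4\lesssim\gamma_*\lesssim\ell^5$ there. Since $\ell^{-5}\notin J$, we have $g(\ell^{-5})>0$. Thus (iii) holds with $t_*$ the unique zero of the increasing function $g$.
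\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, and M.P. Coiculescu. Extending the C\'ordoba-Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing. arXiv:2609.16470, 2026.
\bibitem{AB} J.~Azzam and J.~Bedrossian. Bounded mean oscillation and the uniqueness of active scalar equations. \emph{Trans. Amer. Math. Soc.}, 367, 2015. arXiv:1108.2735.
\bibitem{CDP} A.~Cheskidov, M.~Dai, and S.~Palasek. Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations. Preprint, 2025.
\bibitem{Choi} H.~Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653, 2026.
\bibitem{Coi} M.P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211, 2026.
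\bibitem{CP} M.P. Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data. Preprint, 2025.
\bibitem{CFG} D.~C\'ordoba, D.~Faraco, and F.~Gancedo. Lack of uniqueness for weak solutions of the incompressible porous media equation. \emph{Arch. Ration. Mech. Anal.}, 200, 2011.
\bibitem{CGO} D.~C\'ordoba, F.~Gancedo, and R.~Orive. Analytical behavior of two-dimensional incompressible flow in porous media. \emph{J. Math. Phys.}, 48, 2007.
\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa. Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source. arXiv:2410.22920, 2024.
\bibitem{DS} J.~Dahne and V.~\v Sver\'ak. Non-uniqueness for the complex Ginzburg-Landau equation. arXiv:2609.08985, 2026.
\bibitem{Dai} M.~Dai. Finite-time blowup for 2D unforced IPM. arXiv:2610.06712, 2026.
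\bibitem{Grenier} E.~Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.}, 53, 2000.
\bibitem{HQSZ} T.Y. Hou, X.~Qin, P.~Song, and W.~Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553, 2026.
\bibitem{IV} P.~Isett and V.~Vicol. H\"older continuous solutions of active scalar equations. \emph{Ann. PDE}, 1, 2015.
\bibitem{Komatsu} H.~Komatsu. The implicit function theorem for ultradifferentiable mappings. \emph{Proc. Japan Acad. Ser. A}, 55, 1979.
\bibitem{Lorenz} E.N. Lorenz. The predictability of a flow which possesses many scales of motion. \emph{Tellus}, 21, 1969.
\bibitem{Rusin} W.~Rusin. Logarithmic spikes of gradients and uniqueness of weak solutions to a class of active scalar equations. arXiv:1106.2778, 2011.
\bibitem{Shv} R.~Shvydkoy. Convex integration for a class of active scalar equations. \emph{J. Amer. Math. Soc.}, 24, 2011.
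\bibitem{Sz} L.~Sz\'ekelyhidi, Jr. Relaxation of the incompressible porous media equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 45, 2012.
\bibitem{Vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. Preprints, 2018.
\bibitem{Y63} V.I. Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{Zh. Vychisl. Mat. Mat. Fiz.}, 3, 1963.
\bibitem{Y95} V.I. Yudovich. Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid. \emph{Math. Res. Lett.}, 2, 1995.
\bibitem{ZhengE} F.~Zheng. Finite-time blowup of the Euler equation without forcing. arXiv:2610.02509, 2026.
\bibitem{Zheng} F.~Zheng. Finite-time blowup of the IPM equation from smooth initial data without forcing. arXiv:2610.06544, 2026.
\end{thebibliography}
\end{document}
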